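\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Crss}{\mathcal{C}_{\mathrm{rss}}}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\norm}[1]{\| #1 \|}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{defn}[thrm]{Definition}

\title[Tensor Products of Property (T) Factors]{Tensor Products of Property (T) II$_1$ Factors Realize Every Countable Commutative Semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every countable commutative semigroup embeds into the semigroup of property (T) II$_1$ factors under tensor product, with distinct elements sent to factors which are not stably isomorphic. In particular, there is a property (T) factor which is isomorphic to its tensor cube but not stably isomorphic to its tensor square, and there is one with infinitely many square roots up to stable isomorphism. These results follow from a classification theorem. For every countable Boolean algebra we construct an icc Kazhdan group $\Gamma$ such that all tensor decompositions of $L(\Gamma)$ come from direct product decompositions of $\Gamma$ and are indexed by the given Boolean algebra. We also determine exactly which tensor factors of $L(\Gamma)$ are stably isomorphic.
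\end{abstract}

\maketitle

\section{Introduction}

The isomorphism classes of II$_1$ factors form a commutative semigroup under tensor product, and the study of this semigroup has long been guided by an analogy with the integers. The first prime factors were found by Popa \cite{Po83} and, in the separable case, by Ge \cite{Ge98}. Ozawa proved primeness for all icc hyperbolic groups \cite{Oz04}, and Ozawa and Popa showed that finite tensor products of the resulting factors have a unique prime factorization \cite{OP03}. Later work classified all tensor decompositions of $L(\Gamma)$ for several families of groups $\Gamma$ \cite{CKP14, DHI16, CdSS17}. In particular, de Santiago and Pant treated the groups assembled by finitely many extensions from groups in the class $\Crss$ of Chifan, Ioana and Kida \cite{dSP18}. In each of these theorems the tensor factors of $L(\Gamma)$ come from direct factors of $\Gamma$, and they form a finite Boolean algebra.

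It is now known that factorization need not terminate. Isono and Marrakchi found full factors without a prime factorization, and observed that a group of Meier \cite{Me82} gives a full factor isomorphic to its tensor square \cite{IM19}. Very recently Chifan, Drimbe and Ioana constructed an icc property (T) group with $\Gamma\cong\Gamma\times\Gamma$, answering a question of Popa on the length of tensor decompositions of property (T) factors \cite{CDI26}. One is then led to ask which relations among tensor products can occur, and which laws survive. Since amplifications can be traded between tensor factors, the right notion of equality here is stable isomorphism. The classical test questions, which go back to Tarski, are the following.
\begin{itemize}
\item \emph{The cube problem.} If $M\cong M\ot M\ot M$, is $M$ stably isomorphic to $M\ot M$?
\item \emph{The square root problem.} If $M\ot M\cong N\ot N$, is $M$ stably isomorphic to $N$?
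\item \emph{The Schr\"oder--Bernstein problem.} If each of $M$ and $N$ is a tensor factor of the other, are they stably isomorphic?
\end{itemize}
The analogous questions have negative answers for abelian groups \cite{Co63}, finitely generated groups \cite{TJ74} and countable Boolean algebras \cite{Ke78}. Examples of groups supply isomorphisms of von Neumann algebras, but they do not supply non-isomorphisms, because $L(\Gamma)$ need not determine $\Gamma$ even under property (T) (see \cite{Zh26}). To our knowledge the three problems were open for II$_1$ factors. The non-isomorphic factors dividing one another in \cite[Corollary 5.5]{CDI26} are all amplifications of a single factor.

\subsection{Statement of the main results}

By a \emph{Stone space} we mean a non-empty, compact, metrizable, totally disconnected space. The algebras of clopen subsets of Stone spaces are exactly the non-trivial countable Boolean algebras. Our first theorem classifies the tensor decompositions of a property (T) factor in which this Boolean algebra has been prescribed arbitrarily.

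\begin{main}\label{main:Classification}
Let $Z$ be a Stone space. There exist an icc property (T) group $\Gamma$ and normal subgroups $\Gamma_U\leqslant\Gamma$, indexed by the clopen sets $U\subset Z$, such that:
\begin{enumerate}
\item $\Gamma_Z=\Gamma$, $\Gamma_{U\cup V}=\Gamma_U\times\Gamma_V$ whenever $U\cap V=\emptyset$, and $\Gamma_U$ is non-trivial whenever $U\neq\emptyset$.
\item If $L(\Gamma)=P_1\ot P_2$ with $P_1,P_2$ II$_1$ factors, then there is a unique clopen set $U\subset Z$ such that
\[
P_1^t=uL(\Gamma_U)u^*\quad\text{and}\quad P_2^{1/t}=uL(\Gamma_{Z\setminus U})u^*
\]
for some $t>0$ and some unitary $u\in L(\Gamma)$.
\item For non-empty clopen sets $U,V\subset Z$, the following are equivalent: $L(\Gamma_U)$ and $L(\Gamma_V)$ are stably isomorphic; $\Gamma_U\cong\Gamma_V$; $U$ and $V$ are homeomorphic.
\end{enumerate}
\end{main}

A separable full factor has only countably many tensor decompositions up to stable unitary conjugacy \cite{IM19}. Theorem \ref{main:Classification} thus realizes every Boolean algebra that could possibly occur. Combining it with a theorem of Ketonen \cite{Ke78}, we find that the tensor product obeys no laws other than those of a commutative semigroup, even among the most rigid factors.

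\begin{main}\label{main:Semigroup}
Let $(S,+)$ be a countable commutative semigroup. There exist property (T) II$_1$ factors $M_s=L(\Gamma_s)$, $s\in S$, such that:
\begin{enumerate}
\item $M_s\ot M_{s'}\cong M_{s+s'}$ for all $s,s'\in S$; and
\item $M_s$ is not stably isomorphic to $M_{s'}$ when $s\neq s'$.
\end{enumerate}
\end{main}

In particular, all three test problems have negative answers.

\begin{maincor}\label{main:Examples}
Each of the following occurs among property (T) II$_1$ factors.
\begin{enumerate}
\item A factor $M$ with $M\cong M\ot M\ot M$ which is not stably isomorphic to $M\ot M$.
\item Infinitely many factors, no two stably isomorphic, whose tensor squares are all isomorphic.
\item Two factors which are not stably isomorphic, each isomorphic to a tensor factor of the other.
\item A factor $M$ with no prime tensor factor, all of whose II$_1$ tensor factors are stably isomorphic to $M$.
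\end{enumerate}
\end{maincor}

\subsection{Comments on the Proof}

We replace the finite composition series of \cite{dSP18} by a compact family of quotients $\Gamma\to\Lambda_x$, $x\in Z$, with each $\Lambda_x$ in $\Crss$. Suppose $L(\Gamma)=P_1\ot P_2$. As in \cite{CIK13, CKP14, dSP18}, the dichotomy of Popa and Vaes \cite{PV12}, applied through the comultiplication along $\Gamma\to\Lambda_x$, places one of $P_1,P_2$ inside the algebra of the kernel. Property (T) makes this conclusion hold on a neighborhood of $x$, and compactness then splits $Z$ into two clopen sets. This recovers $Z$ from $L(\Gamma)$.

The main task is to construct $\Gamma$, which has to meet three competing demands. It must have property (T), hence be finitely generated, while splitting along every clopen subset of $Z$. All of the quotients $\Lambda_x$, uncountably many in general, must lie in $\Crss$. Finally, infinitely many prescribed homeomorphisms must be induced by group isomorphisms.

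We start from the property (T) version of the Rips construction \cite{Ri82} due to Ollivier and Wise \cite{OW07}, which gives a Kazhdan group $G$ with an action of a free group $F$. At each $l\in F$ we place two alternative sets of relators, which together would kill $G$. A point $x\in\{0,1\}^F$ selects one set at every $l$ and so defines a quotient $\Lambda_x$ of $G$. Distinct points make incompatible choices, and this forces direct product decompositions. The action of $F$ shifts the choices, and this supplies the isomorphisms. The relators selected by $x$ are infinite in number, but they have bounded length when viewed in the covering space with deck group $F$. As a result $\Lambda_x$ acts freely on a hyperbolic graph of bounded degree, and therefore belongs to $\Crss$.

\section{Preliminaries}

Groups are countable and discrete, and von Neumann algebras are tracial with separable predual. We write $u_g$, $g\in\Gamma$, for the canonical unitaries of $L(\Gamma)$. Two II$_1$ factors $M$ and $N$ are \emph{stably isomorphic} if $N$ is isomorphic to an amplification $M^t$ for some $t>0$. A \emph{tensor factor} of $M$ is a subfactor $A$, possibly finite dimensional, with $M=A\ot(A'\cap M)$.

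\subsection{Property (T) and Relative Amenability}

A bimodule over a finite factor $P$ has \emph{almost central vectors} if it contains a net of unit vectors $\xi_i$ with $\norm{y\xi_i-\xi_iy}\to0$ for all $y\in P$. The factor $P$ has \emph{property (T)} if every such bimodule contains a non-zero central vector. For an icc group $\Gamma$, the factor $L(\Gamma)$ has property (T) precisely when $\Gamma$ does \cite{CJ85}. Property (T) passes to amplifications and to tensor factors.

Let $Q\subset M$ be a unital inclusion with trace preserving conditional expectation $E_Q$ and basic construction $\langle M,e_Q\rangle$. The $M$-bimodule $\mathcal H_Q=L^2(\langle M,e_Q\rangle)$ has the cyclic vector $e_Q$, and
\begin{equation}\label{eq:Coefficient}
\langle ye_Qz,e_Q\rangle=\tau(E_Q(y)E_Q(z))\qquad(y,z\in M).
\end{equation}
A subalgebra $P\subset pMp$ is \emph{amenable relative to} $Q$ if there is a $P$-central state on $p\langle M,e_Q\rangle p$ whose restriction to $pMp$ is the normalized trace. In that case $p\mathcal H_Qp$ has almost $P$-central vectors \cite[Theorem 2.1]{OP07}.

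\subsection{Graphical Small Cancellation}

We follow \cite{Gru15}. A \emph{labelled graph} $\Theta$ is a graph whose edges are oriented and labelled by letters of an alphabet. It is \emph{reduced} if no two edges with the same label leave the same vertex or enter the same vertex. A \emph{piece} is a labelled path admitting two distinct label preserving maps into $\Theta$. The graph satisfies $C'(\lambda)$ if it is reduced and $|p|<\lambda|\gamma|$ whenever a piece $p$ is a subpath of a simple closed path $\gamma$. The group \emph{defined by} $\Theta$ has the letters as generators and the labels of the simple closed paths as relators.

\begin{thrm}[{\cite[Sections 2 and 4]{Gru15}}]\label{thrm:Gruber}
Let $\Theta$ be a $C'(1/6)$ labelled graph with finite components, over a countable alphabet, and let $P$ be the group it defines.
\begin{enumerate}
\item $P$ is torsion-free.
\item Each component of $\Theta$ maps injectively into the Cayley graph of $P$.
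\item Each word of length $n$ which is trivial in $P$ bounds a van Kampen diagram with at most $8n$ faces.
\end{enumerate}
\end{thrm}

In \cite{Gru15} the alphabet is finite. The version above follows at once: $P$ is the direct limit of the groups defined by finite unions of components over finite subalphabets, and all three conclusions pass to this limit.

\begin{thrm}[Gromov \cite{Gro03}; {\cite[Proposition 7.1]{OW07}}]\label{thrm:OW}
For every $\lambda>0$ there are finite $C'(\lambda)$ graphs of arbitrarily large girth, labelled by two letters, which define groups with property (T).
\end{thrm}

\section{Popa's intertwining techniques}

\begin{thrm}[Popa \cite{Po03}]\label{thrm:Popa}
For subalgebras $P\subset pMp$ and $Q\subset qMq$, the following are equivalent.
\begin{enumerate}
\item There are non-zero projections $p_0\in P$ and $q_0\in Q$, a $*$-homomorphism $\theta:p_0Pp_0\to q_0Qq_0$ and a non-zero partial isometry $v\in q_0Mp_0$ with $\theta(y)v=vy$ for all $y\in p_0Pp_0$.
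\item No sequence of unitaries $w_n\in P$ satisfies $\norm{E_Q(yw_nz)}_2\to0$ for all $y\in qM$ and $z\in Mq$.
\end{enumerate}
When $q=1$, they hold if and only if $p\mathcal H_Qp$ contains a non-zero $P$-central vector.
\end{thrm}

We then write $P\prec Q$. We write $P\prec^sQ$ if $Pp'\prec Q$ for every non-zero projection $p'\in P'\cap pMp$. The next lemma collects the standard facts that we use.

\begin{lemma}\label{lem:Facts}
Let $M$ be a II$_1$ factor, and let $P\subset pMp$, $Q\subset qMq$ and $R\subset rMr$ be subalgebras.
\begin{enumerate}
\item If $P\prec Q$ and $Q\prec^sR$, then $P\prec R$.
\item If $P$ is a tensor factor of $pMp$ and $P\prec Q$, then $P\prec^sQ$.
\item If $P\prec Q$, then $Q'\cap qMq\prec P'\cap pMp$.
\item If $M=L(\Gamma)$ and $P\prec^sL(K_i)$ for normal subgroups $K_1,K_2$ of $\Gamma$, then $P\prec^sL(K_1\cap K_2)$.
\item If $M=A\ot B=P_1\ot P_2$ are decompositions into II$_1$ factors with $A\prec P_1$ and $B\prec P_2$, then $P_1^t=uAu^*$ and $P_2^{1/t}=uBu^*$ for some $t>0$ and some unitary $u\in M$.
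\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2) see \cite[Lemma 2.4]{DHI16}, for (3) see \cite[Lemma 3.5]{Va08}, and for (4) see \cite[Lemmas 2.5 and 2.7]{Va10}. In (5), \cite[Proposition 12]{OP03} gives $s>0$ and a unitary $u$ with $uAu^*\subset P_1^s$. By \cite{GK96}, $P_1^s=uAu^*\ot C$ for a subfactor $C\subset uBu^*$. As $C\prec P_2$ and $C\subset P_1^s$, the factor $C$ is not diffuse. So it is a matrix algebra, which we absorb by changing $s$.
\end{proof}

\begin{prop}\label{prop:Open}
Let $Q_1\subset Q_2\subset\cdots$ be unital subalgebras of $M$ generating $Q$, and let $P\subset pMp$ be a factor with property (T). If $P\prec Q$, or if $P$ is amenable relative to $Q$, then $P\prec Q_n$ for some $n$.
\end{prop}

\begin{proof}
In both cases $p\mathcal H_Qp$ has almost $P$-central vectors. We have $\norm{E_{Q_n}(y)-E_Q(y)}_2\to0$ for all $y\in M$, so \eqref{eq:Coefficient} shows that $\mathcal H_Q$ is weakly contained in $\bigoplus_n\mathcal H_{Q_n}$. Hence $\bigoplus_np\mathcal H_{Q_n}p$ has almost $P$-central vectors. By property (T) it has a non-zero central vector, and a non-zero coordinate of this vector gives $P\prec Q_n$.
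\end{proof}

\section{Boolean Products of Groups}

\begin{defn}
Let $Z$ be a Stone space. A group $\Gamma$ is a \emph{Boolean product over $Z$} if it is given normal subgroups $\Gamma_U$, indexed by the clopen sets $U\subset Z$, such that $\Gamma_Z=\Gamma$ and $\Gamma_{U\cup V}=\Gamma_U\times\Gamma_V$ for disjoint $U$ and $V$. The \emph{stalk} at $x\in Z$ is the group $\Gamma/K_x$, where
\[
K_x=\bigcup_{U\not\ni x}\Gamma_U .
\]
\end{defn}

It follows from the definition that $\Gamma_U\cap\Gamma_V=\Gamma_{U\cap V}$, and that $\Gamma_U$ maps onto the stalk at each point of $U$. The basic example is the group of locally constant functions from $Z$ to a fixed non-trivial group. This group is not finitely generated when $Z$ is infinite, so we need another source of examples.

Let $F$ be the free group on $t_1,t_2$. It acts on $\Omega=\{0,1\}^F$ by $(lx)(k)=x(l^{-1}k)$. Suppose that $G$ is a perfect group, and that for $l\in F$ and $i\in\{0,1\}$ we are given subsets $R_{l,i}\subset G$ such that
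\begin{equation}\label{eq:Generate}
R_{l,0}\cup R_{l,1}\ \text{ generates }G\text{ for every }l\in F.
\end{equation}
For $x\in\Omega$, let $N_x$ be the normal closure in $G$ of $\bigcup_{l\in F}R_{l,x(l)}$. For a closed set $Z\subset\Omega$, put
\[
N_Z=\bigcap_{x\in Z}N_x\quad\text{and}\quad G(Z)=G/N_Z,
\]
with the convention $N_\emptyset=G$.

\begin{lemma}\label{lem:Comaximal}
If $Z,Z'\subset\Omega$ are closed and disjoint, then $N_ZN_{Z'}=G$.
\end{lemma}

\begin{proof}
Suppose $N,N',N''$ are normal subgroups with $NN'=NN''=G$. Then $[N',N'']$ maps onto the commutator subgroup of $G/N$, which is all of $G/N$ because $G$ is perfect. Hence
\begin{equation}\label{eq:Intersect}
N(N'\cap N'')=G.
\end{equation}
By compactness there is a finite set $D\subset F$ on which no point of $Z$ agrees with a point of $Z'$. Let $C_1,\ldots,C_m$ and $C'_1,\ldots,C'_n$ be the cylinder sets based on $D$ which meet $Z$ and $Z'$, respectively. The cylinders $C_i$ and $C'_j$ prescribe different values at some $l\in D$, so $N_{C_i}N_{C'_j}=G$ by \eqref{eq:Generate}. Repeated use of \eqref{eq:Intersect} gives $(\bigcap_iN_{C_i})(\bigcap_jN_{C'_j})=G$. These two intersections are contained in $N_Z$ and $N_{Z'}$, respectively.
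\end{proof}

\begin{prop}\label{prop:BooleanProduct}
Let $Z\subset\Omega$ be closed and non-empty. Then $\Gamma=G(Z)$ is a Boolean product over $Z$ with respect to the subgroups $\Gamma_U=N_{Z\setminus U}/N_Z$. Moreover $\Gamma_U\cong G(U)$, and the stalk at $x$ is $G/N_x$. If all of the stalks are icc, then so is $\Gamma$.
\end{prop}

\begin{proof}
For clopen $U\subset Z$ we have $N_U\cap N_{Z\setminus U}=N_Z$, and $N_{Z\setminus U}N_U=G$ by Lemma \ref{lem:Comaximal}. Thus $\Gamma_U\cong G/N_U=G(U)$.

Let $U$ and $V$ be disjoint. Then $\Gamma_U$ and $\Gamma_V$ are normal subgroups of $\Gamma$ which lie in $\Gamma_{U\cup V}$ and intersect trivially. Given $g\in N_{Z\setminus(U\cup V)}$, write $g=g_1g_2$ with $g_1\in N_{Z\setminus U}$ and $g_2\in N_U$. Then
\[
g_2=g_1^{-1}g\in N_{Z\setminus(U\cup V)}\cap N_U=N_{Z\setminus V}.
\]
Therefore $\Gamma_{U\cup V}=\Gamma_U\times\Gamma_V$.

Clearly $K_x\subset N_x/N_Z$. Conversely, an element $g\in N_x$ lies in the normal closure of finitely many of the sets $R_{l,x(l)}$. Hence $g\in N_W$ for some clopen neighborhood $W$ of $x$ in $Z$, and the image of $g$ lies in $\Gamma_{Z\setminus W}\subset K_x$. This identifies the stalk.

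Finally, a non-trivial element of $\Gamma$ has non-trivial image in some stalk. If that stalk is icc, the element has an infinite conjugacy class.
\end{proof}

The next lemma turns arbitrary homeomorphisms into shifts.

\begin{lemma}\label{lem:Coding}
Let $X$ be a Stone space and let $h_1,h_2,\ldots$ be homeomorphisms of $X$. There exist a continuous injection $\iota:X\to\Omega$ and elements $l_n\in F$ such that $\iota(h_n(y))=l_n\,\iota(y)$ for all $n$ and all $y\in X$.
\end{lemma}

\begin{proof}
The elements $l_n=t_1^nt_2t_1^{-n}$ freely generate a subgroup $H$ of infinite index in $F$. Let $H$ act on $X$ by sending $l_n$ to $h_n$. Write $F=\bigsqcup_{m\geq1}Hc_m$, and list the clopen subsets of $X$ as $V_1,V_2,\ldots$, allowing repetitions. The formula
\[
\iota(y)(hc_m)=1_{V_m}(h^{-1}y)\qquad(h\in H,\ m\geq1)
\]
defines a continuous $H$-equivariant map $X\to\Omega$. It is injective because the sets $V_m$ separate points.
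\end{proof}

\section{Relative Strong Solidity and Kazhdan Groups}

\begin{defn}[\cite{CIK13}]
A non-amenable group $\Lambda$ belongs to $\Crss$ if the following holds for every trace preserving action $\Lambda\curvearrowright N$, every projection $p\in M=N\rtimes\Lambda$, and every subalgebra $P\subset pMp$ which is amenable relative to $N$: either $P\prec N$, or the algebra generated by the normalizer of $P$ in $pMp$ is amenable relative to $N$.
\end{defn}

Popa and Vaes proved that every non-amenable, weakly amenable, bi-exact group is in $\Crss$ \cite[Theorem 1.4]{PV12}. A group acting properly on a hyperbolic graph of bounded degree is weakly amenable and bi-exact, whether or not the action is cocompact; see \cite[Theorem 1]{Oz07} and \cite[Proposition 7.1]{BDV18}. We record the consequence that we need.

\begin{lemma}\label{lem:Crss}
A torsion-free non-amenable group $\Lambda$ which acts freely on the vertices of a hyperbolic graph of bounded degree, by graph automorphisms, is icc and belongs to $\Crss$.
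\end{lemma}

\begin{proof}
The action is proper since balls are finite, so $\Lambda\in\Crss$. If $g\neq e$, then $L(\langle g\rangle)$ is diffuse and abelian. The dichotomy with $N=\C$ shows that the centralizer of $g$ is amenable, so it has infinite index.
\end{proof}

The aim of this section is the following theorem.

\begin{thrm}\label{thrm:Groups}
There exist a perfect group $G$ with property (T), an action of $F$ on $G$ by automorphisms, and subsets $R_{l,i}\subset G$ satisfying \eqref{eq:Generate}, such that:
\begin{enumerate}
\item $l(R_{k,i})=R_{lk,i}$ for all $k,l\in F$ and $i\in\{0,1\}$; and
\item for every $x\in\Omega$, the group $\Lambda_x=G/N_x$ is icc and belongs to $\Crss$.
\end{enumerate}
\end{thrm}

\subsection{Two Small Cancellation Graphs}

By Theorem \ref{thrm:OW}, fix a finite $C'(1/100)$ graph $\Theta$ of girth at least $100$, labelled by $\{a,b\}$, which defines a group with property (T). Fix an integer $K\geq250$ larger than the number of vertices of $\Theta$.

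If $a^m$ labels a subpath of a simple closed path $\gamma$ in $\Theta$, then $a^{m-1}$ can be read from two adjacent vertices and so is a piece. Therefore
\begin{equation}\label{eq:Run}
m<|\gamma|/100+1.
\end{equation}
In particular no simple closed path is labelled by a power of $a$. It follows that $a^K$ cannot be read anywhere in $\Theta$.

Consider the ten words
\[
\prod_{k=K+25j+1}^{K+25j+25}a^kb^{-1}a^{-k}b\qquad(0\leq j\leq9).
\]
Each is a product of commutators, has length greater than $50K$, begins with $a$ and ends with $b$. The exponents $k$ that appear lie in $(K,2K]$, and none is used in two different factors. Name these words $r_a$, $r_b$ and $w_{t,s}$, where $t\in\{t_1^{\pm1},t_2^{\pm1}\}$ and $s\in\{a,b\}$. Let $C_{t,s}$, $D_{s,0}$ and $D_{s,1}$ be cycle graphs labelled by the cyclically reduced words
\[
w_{t,s}\,ts^{-1}t^{-1},\qquad r_s,\qquad r_s\,s,
\]
respectively. We call these the \emph{new cycles}. For $i\in\{0,1\}$, put
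\[
\Theta^{(i)}=\Theta\sqcup\bigsqcup_{t,s}C_{t,s}\sqcup D_{a,i}\sqcup D_{b,i}.
\]

\begin{lemma}\label{lem:SmallCancellation}
Each of $\Theta^{(0)}$ and $\Theta^{(1)}$ satisfies $C'(1/6)$.
\end{lemma}

\begin{proof}
Call $b^{-1}a^{-k}b$ a \emph{marker}, where $k$ is one of the exponents above. Each marker can be read at only one place in $\Theta^{(i)}$. Indeed, it does not occur in $\Theta$. The only other words that can be read on a new cycle, in either direction, and that consist of a non-trivial power of $a$ between two letters $b^{\pm1}$, have the form $b^{-1}a^{m}b$ with $m>0$ or $ba^{m}b^{-1}$. So a piece contains neither a marker nor the inverse of one.

A marker has length at most $2K+2$, and consecutive markers on a new cycle are separated by at most $2K+3$ edges. A piece on a new cycle therefore has length at most $6K+5$. This is less than $50K/6$, hence less than one sixth of the length of the cycle.

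Now let $p$ be a piece lying on a simple closed path $\gamma$ of $\Theta$. If $p$ occurs twice in $\Theta$, then $|p|<|\gamma|/100$. Otherwise $p$ also occurs on a new cycle. Its label contains no letter $t_j^{\pm1}$ and no subword $a^{\pm K}$, so it has the form $a^{m}va^{m'}$ with $|v|\leq2$ and $m,m'\in\Z$. By \eqref{eq:Run} and the bound $|\gamma|\geq100$,
\[
|p|<2\big(|\gamma|/100+1\big)+2<|\gamma|/6.\qedhere
\]
\end{proof}

\subsection{A Cantor Set of Quotients}

Let $\widetilde G$ be the group on the generators $a,b,t_1,t_2$ defined by $\Theta\sqcup\bigsqcup C_{t,s}$, and let $G=\langle a,b\rangle\leqslant\widetilde G$. The relations $tst^{-1}=w_{t,s}$ show that $G$ is normal, and killing $a$ and $b$ shows that $\widetilde G=G\rtimes F$. We let $F$ act on $G$ by conjugation.

The group $G$ has property (T), being a quotient of the group defined by $\Theta$. It is also perfect: $[G,G]$ is normal in $\widetilde G$ and contains $w_{t,s}=tst^{-1}$, so it contains $a$ and $b$. For $l\in F$, define
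\[
R_{l,0}=\{\,l\,r_s\,l^{-1}:s\in\{a,b\}\,\},\qquad R_{l,1}=\{\,l\,r_ss\,l^{-1}:s\in\{a,b\}\,\}.
\]
The subgroup generated by $R_{l,0}\cup R_{l,1}$ contains $lal^{-1}$ and $lbl^{-1}$, so it equals $G$. This proves \eqref{eq:Generate}, and part (1) of Theorem \ref{thrm:Groups} is clear.

\begin{proof}[Proof of Theorem \ref{thrm:Groups}]
It remains to prove (2). Fix $x\in\Omega$.

\emph{Step 1: a complex with fundamental group $\Lambda_x$.}
Let $Y$ be the covering space of the presentation complex of $\widetilde G$ corresponding to the subgroup $G$. Its vertex set is $F$ and its edge set is $E=F\times\{a,b,t_1,t_2\}$. The edges $(l,a)$ and $(l,b)$ are loops at $l$, while $(l,t_j)$ runs from $l$ to $lt_j$. Form $Y_x$ from $Y$ by attaching, at each vertex $l$, two $2$-cells along the loops that spell the labels of $D_{a,x(l)}$ and $D_{b,x(l)}$. When joined to the base vertex $e$ by $t_j$-edges, these loops represent the elements of $R_{l,x(l)}$. Hence $\pi_1(Y_x)=G/N_x=\Lambda_x$.

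\emph{Step 2: small cancellation over the alphabet $E$.}
Choose a base vertex in each component of $\Theta^{(0)}$ and $\Theta^{(1)}$, making the same choice for the components they share. The label of every closed path in these graphs has trivial image in $F$. So each component has a unique lift to the $1$-skeleton of $Y$ sending its base vertex to a given $l\in F$. We regard this lift as a copy of the component whose edges are labelled by elements of $E$.

Let $\Theta_x$ be the disjoint union, over all $l\in F$, of the lifts at $l$ of the components of $\Theta^{(x(l))}$. The $2$-cells of $Y_x$ are attached along the labels of the simple closed paths of $\Theta_x$.

We claim that $\Theta_x$ satisfies $C'(1/6)$. It is clearly reduced. Consider two distinct occurrences in $\Theta_x$ of a labelled path with at least one edge. It is impossible for one to lie on a lift of some $D_{s,0}$ and the other on a lift of some $D_{s',1}$. Indeed, such lifts are taken at different vertices $l\neq l'$, and their labels lie in the disjoint sets $\{l\}\times\{a,b\}$ and $\{l'\}\times\{a,b\}$. Therefore both occurrences project into $\Theta^{(i)}$ for a single value of $i$. Their projections are still distinct, because a lift of a connected graph is determined by the image of one edge. The claim now follows from Lemma \ref{lem:SmallCancellation}.

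\emph{Step 3: $\Lambda_x$ is torsion-free and non-amenable.}
Let $P_x$ be the group with generating set $E$ defined by $\Theta_x$. Its presentation complex is obtained from $Y_x$ by identifying all of the vertices. Hence $P_x$ is the free product of $\Lambda_x$ and a free group. By Theorem \ref{thrm:Gruber}(1), $\Lambda_x$ is torsion-free. The loop $(e,a)$ is the label of an edge of $\Theta_x$ with distinct endpoints, so it is non-trivial in $\Lambda_x$ by Theorem \ref{thrm:Gruber}(2). Thus $\Lambda_x$ is infinite. As a quotient of $G$ it has property (T), so it is not amenable.

\emph{Step 4: the universal cover is hyperbolic.}
Let $\widetilde Y_x$ be the universal cover of $Y_x$, and let $\gamma$ be a closed edge path of length $n$ in $\widetilde Y_x$. Its projection to $Y_x$ is a word in $E^{\pm1}$ which is trivial in $P_x$. By Theorem \ref{thrm:Gruber}(3), this word bounds a van Kampen diagram $\mathcal D$ with at most $8n$ faces.

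The label of each edge of $\mathcal D$ is an edge of $Y_x$. Two edges of $\mathcal D$ which are consecutive around a vertex are consecutive on the boundary of a face or on the boundary of $\mathcal D$. Each of these boundaries spells a closed path in $Y_x$. Hence the labels of all edges leaving a given vertex of $\mathcal D$ start at one and the same vertex of $Y_x$. So the labelling defines a combinatorial map $\mathcal D\to Y_x$, and this map lifts to a filling of $\gamma$ in $\widetilde Y_x$.

The perimeters of the $2$-cells are bounded, since $\Theta^{(0)}$ and $\Theta^{(1)}$ are finite. Thus the $1$-skeleton of $\widetilde Y_x$ satisfies a linear isoperimetric inequality, and it is hyperbolic by \cite[Theorem III.H.2.9]{BH99}. Each of its vertices has degree $8$, and $\Lambda_x$ acts freely on it. Lemma \ref{lem:Crss} finishes the proof.
\end{proof}

From now on, $G(Z)$ refers to the group $G$ and the sets $R_{l,i}$ just constructed.

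\begin{cor}\label{cor:Family}
For every non-empty closed set $Z\subset\Omega$, the group $G(Z)$ is icc, has property (T), and is a Boolean product over $Z$ with stalks in $\Crss$. Moreover $G(lZ)\cong G(Z)$ for every $l\in F$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop:BooleanProduct} and Theorem \ref{thrm:Groups}. By Theorem \ref{thrm:Groups}(1), the automorphism $l$ carries $N_x$ onto $N_{lx}$, and hence carries $N_Z$ onto $N_{lZ}$.
\end{proof}

\section{Proof of the Main Theorems}

We begin with a single quotient. The argument is the one used in \cite{CKP14, dSP18}, and property (T) sharpens its conclusion.

\begin{lemma}\label{lem:OneStalk}
Let $\pi:\Gamma\to\Lambda$ be a surjective homomorphism with $\Lambda\in\Crss$, and let $A,B\subset pL(\Gamma)p$ be commuting factors with property (T). Then $A\prec L(\ker\pi)$ or $B\prec L(\ker\pi)$.
\end{lemma}

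\begin{proof}
Write $M=L(\Gamma)$, and let $v_h$, $h\in\Lambda$, be the canonical unitaries of $L(\Lambda)$. Define $\Delta:M\to M\ot L(\Lambda)$ by $\Delta(u_g)=u_g\otimes v_{\pi(g)}$. For $y\in M$ and $g,h\in\Gamma$, comparing Fourier coefficients gives
\[
\big\|E_{M\otimes1}\big((1\otimes v_{\pi(g)})\Delta(y)(1\otimes v_{\pi(h)})\big)\big\|_2=\norm{E_{L(\ker\pi)}(u_gyu_h)}_2 .
\]
By Theorem \ref{thrm:Popa}, a subalgebra $P\subset pMp$ therefore satisfies $P\prec L(\ker\pi)$ if and only if $\Delta(P)\prec M\otimes1$.

Suppose $A\not\prec L(\ker\pi)$. By \cite[Corollary F.14]{BO08} there is an abelian subalgebra $A_0\subset\Delta(A)$ with $A_0\not\prec M\otimes1$. View $M\ot L(\Lambda)$ as the crossed product by the trivial action of $\Lambda$ on $M$. Since $\Lambda\in\Crss$ and $\Delta(B)$ commutes with $A_0$, the algebra $\Delta(B)$ is amenable relative to $M\otimes1$. Proposition \ref{prop:Open}, applied to a constant sequence, gives $\Delta(B)\prec M\otimes1$. Hence $B\prec L(\ker\pi)$.
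\end{proof}

The next theorem applies to any Boolean product with the stated properties, and not only to the groups $G(Z)$.

\begin{thrm}\label{thrm:Classification}
Let $\Gamma$ be an icc property (T) group which is a Boolean product over $Z$ with all stalks in $\Crss$. Put $M=L(\Gamma)$ and $M_U=L(\Gamma_U)$, and let $p\in M$ be a non-zero projection.
\begin{enumerate}
\item For every tensor factor $A$ of $pMp$, with $B=A'\cap pMp$, there is a unique clopen set $U=U(A)$ such that $A\prec M_U$ and $B\prec M_{Z\setminus U}$. It also satisfies $M_U\prec A$ and $M_{Z\setminus U}\prec B$.
\item For tensor factors $A_1,A_2$ of $pMp$, we have $A_1\prec A_2$ if and only if $U(A_1)\subset U(A_2)$.
\item Every clopen subset of $Z$ has the form $U(A)$.
\end{enumerate}
\end{thrm}

\begin{proof}
Each $M_U$ is a tensor factor of $M$ with relative commutant $M_{Z\setminus U}$. If $U\neq\emptyset$, then $\Gamma_U$ maps onto a stalk, so $M_U$ is of type II$_1$. We first observe that
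\begin{equation}\label{eq:Order}
M_U\prec M_V\quad\Longleftrightarrow\quad U\subset V.
\end{equation}
Indeed, if $W=U\setminus V$ is non-empty, take distinct elements $g_n\in\Gamma_W$. They lie in distinct cosets of the normal subgroup $\Gamma_V$, so the unitaries $u_{g_n}$ show that $M_U\not\prec M_V$. The converse is trivial. Note also that, by Lemma \ref{lem:Facts}(1) and (2), the relation $\prec$ is transitive on tensor factors of corners of $M$.

(1) The factors $A$ and $B$ have property (T). Fix $x\in Z$. By Lemma \ref{lem:OneStalk}, one of them satisfies $\prec L(K_x)$. If $W_1\supset W_2\supset\cdots$ is a basis of clopen neighborhoods of $x$, then $L(K_x)$ is generated by the increasing sequence of algebras $M_{Z\setminus W_n}$. By Proposition \ref{prop:Open}, $x$ has a clopen neighborhood $W$ such that
\[
A\prec M_{Z\setminus W}\quad\text{or}\quad B\prec M_{Z\setminus W}.
\]
Cover $Z$ by finitely many such sets $W$. Let $W_A$ be the union of those for which the first alternative holds, and let $W_B$ be the union of the others. Parts (2) and (4) of Lemma \ref{lem:Facts} give
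\[
A\prec M_{Z\setminus W_A}\quad\text{and}\quad B\prec M_{Z\setminus W_B}.
\]
Put $U=Z\setminus W_A$. Since $W_A\cup W_B=Z$, we have $Z\setminus W_B\subset Z\setminus U$. Thus $A\prec M_U$ and $B\prec M_{Z\setminus U}$.

For any clopen set $U$ with these two properties, Lemma \ref{lem:Facts}(3) yields $M_U\prec A$ and $M_{Z\setminus U}\prec B$. If $U'$ is another such set, then $M_U\prec A\prec M_{U'}$, so $U\subset U'$ by \eqref{eq:Order}. By symmetry $U=U'$.

(2) By (1) and transitivity, $A_1\prec A_2$ is equivalent to $M_{U(A_1)}\prec M_{U(A_2)}$. Now apply \eqref{eq:Order}.

(3) We have $U(\C p)=\emptyset$. If $U\neq\emptyset$, choose a unitary $w\in M$ such that $q=wpw^*$ lies in $M_U$. Then $qMq=qM_Uq\ot qM_{Z\setminus U}$, and $A=w^*(qM_Uq)w$ satisfies $U(A)=U$.
\end{proof}

\begin{cor}\label{cor:Invariant}
Let $\Gamma$ and $\Gamma'$ be as in Theorem \ref{thrm:Classification}, over Stone spaces $Z$ and $Z'$. If $L(\Gamma)$ and $L(\Gamma')$ are stably isomorphic, then $Z$ and $Z'$ are homeomorphic.
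\end{cor}

\begin{proof}
By symmetry we may assume that $L(\Gamma')\cong pL(\Gamma)p$. For a II$_1$ factor $N$, let $\mathcal T(N)$ be the partially ordered set obtained from the tensor factors of $N$, preordered by $\prec$, by identifying those which intertwine into each other. This is an isomorphism invariant of $N$. For subalgebras of $pL(\Gamma)p$, the relation $\prec$ is the same whether it is computed in $pL(\Gamma)p$ or in $L(\Gamma)$. Theorem \ref{thrm:Classification} therefore identifies $\mathcal T(pL(\Gamma)p)$ with the clopen subsets of $Z$, and $\mathcal T(L(\Gamma'))$ with the clopen subsets of $Z'$. The two Boolean algebras are thus isomorphic, and Stone duality gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:Classification}]
Let $X=Z\times\{1,2\}$. For each pair $(U,V)$ of homeomorphic non-empty clopen subsets of $Z$, including the pairs with $U=V$, choose a homeomorphism of $X$ which exchanges $U\times\{1\}$ with $V\times\{2\}$ and is the identity elsewhere. There are countably many such pairs. Let $\iota:X\to\Omega$ be the map given by Lemma \ref{lem:Coding} for these homeomorphisms. Identify $Z$ with $\iota(Z\times\{1\})$, and let $\Gamma=G(Z)$ with its subgroups $\Gamma_U\cong G(U)$. By Corollary \ref{cor:Family}, $\Gamma$ is icc, has property (T), and satisfies (1).

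For (2), let $U=U(P_1)$ be given by Theorem \ref{thrm:Classification} with $p=1$. Since $P_1$ and $P_2$ are diffuse, both $U$ and $Z\setminus U$ are non-empty. We have $L(\Gamma_U)\prec P_1$ and $L(\Gamma_{Z\setminus U})\prec P_2$, so Lemma \ref{lem:Facts}(5) provides $t$ and $u$. Conversely, any clopen set $U$ for which such $t$ and $u$ exist satisfies $P_1\prec L(\Gamma_U)$ and $P_2\prec L(\Gamma_{Z\setminus U})$, and so equals $U(P_1)$.

For (3), suppose first that $U$ and $V$ are homeomorphic. Then $\iota(U\times\{1\})$ and $\iota(V\times\{1\})$ are both $F$-translates of $\iota(V\times\{2\})$, so $\Gamma_U\cong\Gamma_V$ by Corollary \ref{cor:Family}. Isomorphic groups have isomorphic von Neumann algebras. Finally, if $L(\Gamma_U)$ and $L(\Gamma_V)$ are stably isomorphic, then Corollary \ref{cor:Invariant}, applied to $G(U)$ and $G(V)$, shows that $U$ and $V$ are homeomorphic.
\end{proof}

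\begin{proof}[Proof of Theorem \ref{main:Semigroup}]
Ketonen's theorem \cite{Ke78} states that every countable commutative semigroup embeds into the semigroup of isomorphism classes of countable Boolean algebras under direct product. Apply it to $S$ with a new neutral element adjoined. Then no element of $S$ is sent to the one-element Boolean algebra, which is neutral for the direct product. By Stone duality we obtain pairwise non-homeomorphic Stone spaces $X_s$, $s\in S$, such that $X_s\sqcup X_{s'}$ is homeomorphic to $X_{s+s'}$.

Let $Z$ be the disjoint union of two copies $X_s^1,X_s^2$ of each $X_s$, compactified by one point if $S$ is infinite. Let $\Gamma$ be the group given by Theorem \ref{main:Classification} for $Z$. Put $\Gamma_s=\Gamma_{X_s^1}$ and $M_s=L(\Gamma_s)$. Being a non-trivial direct factor of $\Gamma$, the group $\Gamma_s$ is icc and has property (T). Parts (1) and (3) of Theorem \ref{main:Classification} give
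\[
\Gamma_s\times\Gamma_{s'}\cong\Gamma_{X_s^1}\times\Gamma_{X_{s'}^2}=\Gamma_{X_s^1\cup X_{s'}^2}\cong\Gamma_{s+s'},
\]
so $M_s\ot M_{s'}\cong M_{s+s'}$. If $s\neq s'$, then $X_s$ and $X_{s'}$ are not homeomorphic, and part (3) shows that $M_s$ and $M_{s'}$ are not stably isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:Examples}]
For (1), apply Theorem \ref{main:Semigroup} to $S=\Z/2\Z$ and let $M=M_1$. The factors $M$ and $M\ot M$ then give (3). For (2), take $S=\bigoplus_{n\geq1}\Z/2\Z$, so that $M_s\ot M_s\cong M_0$ for every $s$.

For (4), apply Theorem \ref{main:Classification} to the Cantor set $Z$ and let $M=L(\Gamma)$. Every non-empty clopen subset of $Z$ is homeomorphic to $Z$. Hence every II$_1$ tensor factor of $M$ is stably isomorphic to $M$, and $M\cong M\ot M$. In particular none of these tensor factors is prime.
\end{proof}

\section{Closing remarks}

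Theorem \ref{main:Semigroup} also holds with McDuff factors in place of property (T) factors. Let $R$ be the hyperfinite II$_1$ factor. The factors $M_s\ot R$ multiply according to $S$ because $R\ot R\cong R$. They remain distinct because $M\ot R\cong N\ot R$ forces full factors $M$ and $N$ to be stably isomorphic \cite[Theorem 5.1]{Po06}.

One feature of unique factorization does survive in our examples. Their tensor factors form a Boolean algebra, so any two tensor decompositions have a common refinement up to stable unitary conjugacy. Our methods depend on having enough quotients in $\Crss$, and they leave two general questions unanswered. Do any two tensor decompositions of a full II$_1$ factor have a common refinement in this sense? And does every tensor decomposition of $L(\Gamma)$ come from a direct product decomposition of $\Gamma$ when $\Gamma$ is an arbitrary icc group with property (T)?

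\begin{thebibliography}{CdSS17}

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BDV18]{BDV18} A. Brothier, T. Deprez and S. Vaes, \emph{Rigidity for von Neumann algebras given by locally compact groups and their crossed products}, Comm. Math. Phys. 361 (2018).

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[CdSS17]{CdSS17} I. Chifan, R. de Santiago and W. Sucpikarnon, \emph{Tensor product decompositions of II$_1$ factors arising from extensions of amalgamated free product groups}, Comm. Math. Phys. 364 (2018).

\bibitem[CDI26]{CDI26} I. Chifan, D. Drimbe and A. Ioana, \emph{Property (T) groups with arbitrarily long direct product decompositions}, arXiv:2612.06551.

\bibitem[CIK13]{CIK13} I. Chifan, A. Ioana and Y. Kida, \emph{W$^*$-superrigidity for arbitrary actions of central quotients of braid groups}, Math. Ann. 361 (2015).

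\bibitem[CKP14]{CKP14} I. Chifan, Y. Kida and S. Pant, \emph{Primeness results for von Neumann algebras associated with surface braid groups}, Int. Math. Res. Not. (2016).

\bibitem[CJ85]{CJ85} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985).

\bibitem[Co63]{Co63} A. L. S. Corner, \emph{On a conjecture of Pierce concerning direct decomposition of abelian groups}, Proc. Colloq. Abelian Groups, Tihany, 1963.

\bibitem[dSP18]{dSP18} R. de Santiago and S. Pant, \emph{Classification of tensor decompositions of II$_1$ factors associated with poly-hyperbolic groups}, arXiv preprint, 2018.

\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff and A. Ioana, \emph{Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. 757 (2019).

\bibitem[Ge98]{Ge98} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. 147 (1998).

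\bibitem[GK96]{GK96} L. Ge and R. Kadison, \emph{On tensor products of von Neumann algebras}, Invent. Math. 123 (1996).

\bibitem[Gro03]{Gro03} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

\bibitem[Gru15]{Gru15} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[IM19]{IM19} Y. Isono and A. Marrakchi, \emph{Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[Ke78]{Ke78} J. Ketonen, \emph{The structure of countable Boolean algebras}, Ann. of Math. 108 (1978).

\bibitem[Me82]{Me82} D. Meier, \emph{Non-Hopfian groups}, J. London Math. Soc. 26 (1982).

\bibitem[OW07]{OW07} Y. Ollivier and D. Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[Oz04]{Oz04} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).

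\bibitem[Oz07]{Oz07} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem[OP03]{OP03} N. Ozawa and S. Popa, \emph{Some prime factorization results for type II$_1$ factors}, Invent. Math. 156 (2004).

\bibitem[OP07]{OP07} N. Ozawa and S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

\bibitem[Po83]{Po83} S. Popa, \emph{Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory 9 (1983).

\bibitem[Po03]{Po03} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem[Po06]{Po06} S. Popa, \emph{Deformation and rigidity for group actions and von Neumann algebras}, Proc. ICM (Madrid, 2006), Vol. I, Eur. Math. Soc., 2007.

\bibitem[PV12]{PV12} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

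\bibitem[Ri82]{Ri82} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\bibitem[TJ74]{TJ74} J. M. Tyrer Jones, \emph{Direct products and the Hopf property}, J. Austral. Math. Soc. 17 (1974).

\bibitem[Va08]{Va08} S. Vaes, \emph{Explicit computations of all finite index bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[Va10]{Va10} S. Vaes, \emph{One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor}, Math. Ann. 355 (2013).

\bibitem[Zh26]{Zh26} S. Zhou, \emph{ICC property (T) groups without W$^*$-superrigidity}, arXiv:2608.02327.

\end{thebibliography}

\end{document}
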